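\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Rm}{Rm}

\title[Global regularity for the Einstein--Vlasov system]{Global regularity for the 2+1 dimensional Einstein--Vlasov system without symmetry}
\author{Claude}
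\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 2+1 dimensional Einstein--Vlasov system, with massive or massless particles, for data of arbitrary size and with no symmetry. Its solutions describe 3+1 dimensional spacetimes with a translational Killing field. We prove that the maximal Cauchy development of every smooth asymptotically flat data set with compactly supported matter is causally geodesically complete, so that strong cosmic censorship holds. We also prove future completeness for all expanding non-vacuum data on closed surfaces, under a sharp lower bound on the total rest mass when the Euler characteristic is positive. First, we show that momenta are uniformly bounded in the past of any convex Cauchy surface. Then we use an extension argument and the Gauss--Bonnet formula to show that such surfaces sweep out a complete spacetime.
\end{abstract}

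\maketitle

\section{Introduction}

\subsection{Introduction and previous results}
Let $(M,g)$ be a time oriented Lorentzian manifold of dimension 2+1. Fix $m\ge0$, and let $P_m\subset TM$ be the set of nonzero future directed vectors $p$ with $g(p,p)=-m^2$. The Einstein--Vlasov system for $g$ and a function $f\ge0$ on $P_m$ is
\begin{equation}\label{EV}
\begin{cases}
G_{\mu\nu}=T_{\mu\nu}:=\displaystyle\int_{P_m\cap T_xM} f\,p_\mu p_\nu\,d\mu,\\[2mm]
p^\mu\partial_{x^\mu}f-\Gamma^i_{\mu\nu}p^\mu p^\nu\partial_{p^i}f=0 .
\end{cases}
\end{equation}
Here $G$ is the Einstein tensor and $d\mu=dp^1dp^2/p^0$ in an orthonormal frame. The second equation says that $f$ is constant along the geodesic flow.

Penrose's cosmic censorship conjectures concern solutions with large data. They predict that, generically, singularities are hidden from infinity and the maximal Cauchy development cannot be extended. The rigorous large data theory is mostly confined to symmetry classes in which the equations have one space dimension. The natural next case is that of a single translational Killing field, where the equations reduce to 2+1 dimensional gravity coupled to matter. There one expects that asymptotically flat data form no singularities at all. For the vacuum equations, which reduce to an Einstein--wave map system, this conjecture is stated in \cite{AGS}.

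For large data this expectation has been confirmed in the presence of an additional rotational symmetry. Berger, Chru\'sciel and Moncrief \cite{BCM} treated cylindrically symmetric electrovacuum spacetimes, and Andersson, Gudapati and Szeftel \cite{AGS} treated equivariant Einstein--wave maps. Chen and Zhou \cite{CZ}, whose work is our starting point, proved global regularity for a class of data for the Einstein--Klein--Gordon system with $U(1)\times\R$ isometry group. See also Cicortas \cite{Ci} for circularly symmetric scalar fields with a negative cosmological constant. These proofs use the rotation in an essential way, since it confines a first singularity to the axis. Without it, the known global theorems are for small data \cite{CBM,Hu}.

The situation for collisionless matter is similar. In 3+1 dimensions Minkowski space is stable \cite{Ta,FJS,LT}, while the results on cosmic censorship assume symmetry \cite{DR,An}. In 2+1 dimensions Fajman constructed future complete isotropic solutions with massive particles on closed surfaces \cite{F1}, and proved nonlinear stability theorems in this setting \cite{F2,F3}. Vacuum solutions in 2+1 dimensions are flat, and on closed surfaces they are understood for all data \cite{Me,AMT}.

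In this paper we solve the large data problem for \eqref{EV} with no symmetry assumption. We know of no earlier proof of cosmic censorship for all asymptotically flat data of an Einstein--matter system which has local degrees of freedom and is not reduced by symmetry to one space dimension.

\subsection{The 3+1 dimensional spacetime with $\R$ isometry group}
A solution of \eqref{EV} defines the metric ${}^{(4)}g=g+dz^2$ on $M\times\R$, whose Einstein tensor is
\[
{}^{(4)}G=T+(\tr T)\,dz^2=\int f\,(p\otimes p-m^2dz^2)\,d\mu .
\]
For $m>0$ this describes a collisionless gas of straight cosmic strings parallel to the $z$-axis. For $m=0$ it describes massless particles moving orthogonally to $\partial_z$. The product is causally geodesically complete whenever $(M,g)$ is.

The massless case is also the geometric optics model for the vacuum conjecture. Huneau and Luk \cite{HL1,HL2} have shown, under suitable assumptions, that high frequency limits of translation invariant vacuum spacetimes obey the 2+1 dimensional Einstein--wave map--massless Vlasov equations. When the limiting wave map is constant, these are the equations \eqref{EV} with $m=0$.

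\subsection{The Cauchy data}
For a spacelike surface $S$ with future unit normal $\nu$ we put $k_S(X,Y)=g(\nabla_X\nu,Y)$, so that future hyperboloids in Minkowski space have $k_S>0$. Traces and determinants of $k_S$ refer to the induced metric.

\begin{definition}
A \emph{Cauchy data set} $(\Sigma,h,k,f_0)$ consists of a connected surface $\Sigma$, a smooth Riemannian metric $h$, a smooth symmetric 2-tensor $k$ and a function $0\le f_0\in C_c^\infty(T\Sigma)$, supported away from the zero section if $m=0$, such that
\[
K_h+\det k=\int f_0\sqrt{m^2+|p|^2}\,dp,\qquad
\dv k-d\tr k=-\int f_0\,h(p,\cdot)\,dp .
\]
Here $K_h$ is the Gauss curvature.
\end{definition}

Outside the matter the spacetime is flat. The exterior of an isolated system with deficit angle $2\pi(1-\alpha)$ and spin parameter $a$ is \cite{DJH}
\begin{equation}\label{cone}
g_{\alpha,a}=-(dt+a\,d\theta)^2+dr^2+r^2d\theta^2,\qquad \theta\in\R/2\pi\alpha\mathbb Z,\quad r>|a| .
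\end{equation}

\begin{definition}
A Cauchy data set is \emph{asymptotically flat} if $\Sigma\cong\R^2$ and, outside a compact disc, the data are the vacuum data induced by $g_{\alpha,a}$ on $\{t=0,\ r>r_0\}$, for some $\alpha>0$, $a\in\R$ and $r_0>|a|$.
\end{definition}

Large data without symmetry are easy to construct. Let $0\le\varrho\in C_c^\infty(\R^2)$ be any function with $\int\varrho<2\pi$. Put $\lambda=-\frac1{2\pi}\log|\cdot|*\varrho$, $h=e^{2\lambda}|dy|^2$ and $k=0$, and take any $f_0$ as above which is even in $p$ and has energy density $e^{-2\lambda}\varrho$. These data are asymptotically flat with deficit angle $\int\varrho$.

We shall use the two quantities
\[
\cN=\int_\Sigma\int f_0\,dp\,dA,\qquad
\Theta=\int_{\{k<0\}}\det k\,dA .
\]
The first is the number of particles. In the second, $\{k<0\}$ is the set where $k$ is negative definite, so $\Theta=0$ if $\tr k\ge0$.

\subsection{The problem of global well-posedness}
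We take the following local theory as known. Parts (i) and (ii) are the theorem of Choquet-Bruhat and Geroch \cite{CBG} for \eqref{EV} and its domain of dependence property. Part (iii) is local existence in wave coordinates. See \cite{CB,Ri}, and \cite{Sv} for massless particles.

\begin{theorem}\label{local}
\emph{(i)} Every Cauchy data set has a smooth maximal Cauchy development $(M,g,f)$, unique up to isometry.

\emph{(ii)} If $S$ is an open subset of a smooth spacelike Cauchy surface of $M$, then every globally hyperbolic development of the data on $S$ embeds isometrically in $M$, by a map which is the identity on $S$.

\emph{(iii)} Let a family of data on a closed disc be bounded in $C^\infty$, with $h$ uniformly positive definite and $f_0$ supported in a fixed compact set, disjoint from $\{p=0\}$ if $m=0$. Then their developments contain a coordinate ball of fixed radius about the centre of the disc, on which $g$ and $g^{-1}$ are uniformly bounded in $C^1$. The coordinates extend those of the disc, and on the disc the remaining coordinate vector is the unit normal.
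\end{theorem}

Part (ii) applies to the interior of any compact acausal spacelike disc in $M$, since such a disc extends to a spacelike Cauchy surface \cite{BS}.

We write $\ip\cdot\cdot$ for $g$, $n$ for the future unit normal of $\Sigma$, $d$ for the Lorentzian distance, and $M^+=J^+(\Sigma)$. For $x\in M^+$ let $\ell(x)=d(\Sigma,x)$, and let $N(x)$ be the unit tangent at $x$ of any longest geodesic from $\Sigma$ to $x$. On $\Sigma$ we put $N=n$. If $X\neq0$ is a future causal vector, its geodesic $c$ crosses $\Sigma$ exactly once. We call the value of $-\ip{c'}n$ at the crossing the \emph{initial energy} $E_0(X)$. It depends continuously on $X$.

Our main results are the following.

\begin{theorem}\label{main1}
Let $m\ge0$. The maximal Cauchy development of any asymptotically flat Cauchy data set for \eqref{EV} is future and past causally geodesically complete. Moreover, there is a constant $C$, depending only on $(\Sigma,h,k)$, such that
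\begin{equation}\label{blue}
-\ip XN\le C\,E_0(X)
\end{equation}
for all future causal vectors $X$ on $M^+$. In particular, the components of $T$ and of the curvature in orthonormal frames with $e_0=N$ are uniformly bounded on $M^+$.
\end{theorem}

\begin{theorem}\label{main2}
Let $m\ge0$ and let $\Sigma$ be closed. Assume that $f_0\not\equiv0$ and
\begin{equation}\label{mass}
2\pi\chi(\Sigma)+\Theta\le m\cN .
\end{equation}
Then the maximal Cauchy development is future causally geodesically complete and \eqref{blue} holds. In particular, this is so for all non-vacuum data with $\tr k\ge0$ if $\chi(\Sigma)\le0$, and for all data on the sphere with $\tr k\ge0$ and $m\cN\ge4\pi$.
\end{theorem}

\begin{remark}
A globally hyperbolic, timelike complete spacetime has no extension even with a continuous metric \cite{GLS}. Thus Theorem \ref{main1} gives strong cosmic censorship in its $C^0$ form, for $g$ and for ${}^{(4)}g$, with no genericity condition.
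\end{remark}

\begin{remark}
The constant $4\pi$ is sharp; compare \cite{F1}. An isotropic solution $-dt^2+s(t)^2g_{\mathbb S^2}$ with density $\rho$ and pressure $\mathsf p$ satisfies $\dot s^2=\rho s^2-1$ and $\ddot s=-\mathsf p s$, and $4\pi\rho s^2\to m\cN$ as $s\to\infty$. If $m\cN<4\pi$, then $s$ is bounded, $\ddot s$ has a negative upper bound, and an initially expanding solution recollapses in finite time.
\end{remark}

\begin{remark}
The conjecture of \cite{AGS} for the vacuum equations is not settled here. We use that $T(X,X)\ge0$ for \emph{every} vector $X$, and this fails for scalar fields and wave maps.
\end{remark}

In dimension 2+1 the positivity of $T$ is a sign condition on the whole curvature tensor. It makes the distance to a convex surface lying in the future a convex function along all geodesics, and the derivative of this function is a particle energy. So all momenta are bounded in the past of a convex Cauchy surface, however far away the surface is. The problem becomes that of finding such surfaces. If they did not recede to infinite distance, there would be a last one, and it could have no strictly convex point. The Gauss--Bonnet formula shows that it must have one.

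The convexity is a Lorentzian counterpart of that used by Cheeger and Gromoll \cite{CG}, and it is familiar in Lorentzian comparison geometry \cite{AH,AK}. Galloway and Ling \cite{GL} use the same sign of the timelike curvatures in spacetimes which are assumed to be complete. Convex surfaces are a basic tool for 2+1 dimensional spacetimes of constant curvature \cite{Me,BBZ}. We also use Perron's method, the weak continuity of Monge--Amp\`ere expressions \cite{Fu}, and the fact, exploited in \cite{Ta}, that curvature controls the derivatives of $f$ through the Jacobi equation.

In Section 2 we collect the geometric properties of \eqref{EV} and define the domains with convex boundary that we work with. In Section 3 we bound the momenta in these domains. In Section 4 we show that there is a largest such domain, unless their boundaries recede to infinite distance. In Section 5 we rule out a largest domain and prove the main theorems.

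\section{The 2+1 dimensional Einstein--Vlasov system}

From now on $(M,g,f)$ is the maximal Cauchy development of asymptotically flat data or of data on a closed surface. We use standard causality theory \cite[Chapter 14]{ON}. In particular, $d$ is continuous and is attained by geodesics, $J^-(\cC)\cap M^+$ is compact when $\cC$ is compact, and no inextendible causal curve remains in a compact set.

\subsection{The curvature}
Let $\Rm(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, and let $X\times Y$ be the vector dual to $X\wedge Y$. Then
\begin{equation}\label{sign}
\ip{\Rm(X,Y)Y}X=G(X\times Y,X\times Y)=\int f\,\ip p{X\times Y}^2d\mu\ge0 .
\end{equation}
Indeed, the first two expressions are quadratic forms in $X\wedge Y$. For spacelike orthonormal $X,Y$ their equality is the definition of $G$, so they agree on an open set and hence everywhere. In particular, the frame components of $\Rm$ are constant linear combinations of those of $T$. The Gauss equation of a spacelike surface $S$ becomes
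\begin{equation}\label{gauss}
K_S=T(\nu,\nu)-\det k_S .
\end{equation}

\begin{lemma}\label{var}
Let $\gamma:[0,l]\to M$, $l>0$, be a future directed unit timelike geodesic which ends orthogonally at an interior point of a spacelike surface $S$, and put $U=\gamma'(0)$. Let $c$ be a smooth curve with $c(0)=\gamma(0)$, and let $Y$ be the parallel field along $\gamma$ with $Y(0)=c'(0)+\ip{c'(0)}UU$. Then for small $s$ there are timelike curves from $c(s)$ to $S$ whose lengths $L(s)$ are smooth in $s$ and satisfy
\[
L(0)=l,\qquad L'(0)=\ip U{c'},\qquad L''(0)\ge\ip U{\nabla_{c'}c'}+k_S(Y(l),Y(l)).
\]
\end{lemma}

\begin{proof}
Take a variation of $\gamma$ with initial points $c(s)$, final points in $S$, and variation field $X(\tau)=Y(\tau)-(1-\tau/l)\ip{c'(0)}U\gamma'(\tau)$. The normal part of $X$ is parallel. Hence the variation formulas \cite[Chapter 10]{ON} read
\[
L'(0)=-\big[\ip{\gamma'}X\big]_0^l,\qquad
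L''(0)=-\big[\ip{\gamma'}{\nabla_sX}\big]_0^l+\int_0^l\ip{\Rm(Y,\gamma')\gamma'}Y\,d\tau .
\]
The boundary term at $l$ in $L''(0)$ is $k_S(Y,Y)$, and the integral is nonnegative by \eqref{sign}.
\end{proof}

We say that a smooth function $L$ \emph{supports} a function $w$ at a point if $L\le w$ near the point, with equality at the point. Let $w$ be continuous on an interval. If at each interior point $s$ it has a support with $L''(s)\ge0$, then $w$ is convex. If at each interior point it has a support with $L'(s)\ge\lambda(s)$, where $\lambda$ is continuous, then $w-\int\lambda$ is nondecreasing. We use these two elementary facts repeatedly.

\subsection{Graphs}
Let $(s,y)$ be coordinates in which $\partial_s$ is future timelike. The graph $\{s=\phi(y)\}$ is spacelike if and only if $\omega=ds-d\phi$ is timelike. Its future unit normal is then $-\beta\omega^\sharp$, where $\beta=(-g^{-1}(\omega,\omega))^{-1/2}$, and its second fundamental form is
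\begin{equation}\label{graph}
k_{ij}=\beta\,\big(\partial_i\partial_j\phi+\cA_{ij}(y,\phi,D\phi)\big).
\end{equation}
Here $\cA$ is a polynomial in $D\phi$ whose coefficients are Christoffel symbols. At a given point, the spacelike slopes with $\beta\le C$ form a closed convex set.

\subsection{The exterior region}
This subsection concerns asymptotically flat data. The functions $t+a\theta$, $r\cos\theta$, $r\sin\theta$ are local Minkowski coordinates for \eqref{cone}. In them the surface $\{t=\Phi(r)\}$ is the graph of $\Phi(r)+a\theta$, whose Hessian in the orthonormal polar frame is
\begin{equation}\label{hess}
\begin{pmatrix}\Phi''&-a/r^2\\-a/r^2&\Phi'/r\end{pmatrix}.
\end{equation}
Taking $\Phi=0$, we see that $|k|=O(r^{-2})$ and $\det k\le0$ in the exterior, so $\Theta<\infty$. We fix $\sigma\in(0,1)$ such that
\begin{equation}\label{sigma}
\frac{2\pi\alpha}{\sqrt{1-\sigma^2}}>2\pi+\Theta ,
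\end{equation}
and put $\sigma'=(1+\sigma)/2$ and $\delta=\sigma'-\sigma$. After increasing $r_0$ we have $\sigma r_0>|a|$ and $1-a^2/r_0^2\ge\sigma'^2$. For $\tau\in\{\sigma,1\}$ define
\[
\Phi_\tau(r)=\int_{r_0}^r\sqrt{\tau^2-a^2/\rho^2}\,d\rho=\tau r+O(1).
\]
The gradient of $t\pm\Phi_\tau(r)$ has square $\tau^2-1$. So $\{t=\Phi_\sigma(r)+\mathrm{const}\}$ is spacelike. Its second fundamental form is nonnegative, since for $\Phi=\Phi_\sigma$ the matrix \eqref{hess} has positive trace and zero determinant.

The region $\cE=\{r>r_0,\ |t|<\Phi_1(r)\}$ is a globally hyperbolic development of the exterior data. By Theorem \ref{local}(ii) we regard it as a subset of $M$. Conditions on $t$ and $r$ will always refer to points of $\cE$. Note that $r$ is bounded on $\cC\cap\cE$ for every compact $\cC\subset M^+$, because $J^-(\cC)\cap\Sigma$ is compact. Completing the square in $d\theta$ in \eqref{cone}, we find that a future causal curve $c$ in $\cE$ satisfies
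\begin{equation}\label{speed}
t'\ge\sigma'\sqrt{r'^2-\ip{c'}{c'}},\qquad\text{hence}\qquad (t-\sigma r)'\ge\delta\sqrt{-\ip{c'}{c'}} .
\end{equation}
A \emph{wedge} is a set
\[
W(C,R)=\{r\ge R,\ 0\le t\le\sigma r+C\},
\]
where $C\ge0$ and $R$ is so large that $\sigma r+C<\Phi_1(r)$ for $r\ge R$. It is closed in $M$.

\begin{lemma}\label{wedge}
Let $W=W(C,R)$ be a wedge.

\emph{(i)} $J^+(\cC)\cap W$ is compact for every compact $\cC\subset M^+$.

\emph{(ii)} Let $A\subset M^+$ satisfy $A\cap\{r\ge R\}\subset W$. A future causal curve in $A$ which starts at a point $(t_1,r_1,\theta_1)$ with $r_1>2R+2C$ stays in $W$, and its length is at most $(C+\sigma r_1-t_1)/\delta$.
\end{lemma}

\begin{proof}
(i) By \eqref{speed}, a past causal curve from a point of $W$ at radius $r$ meets $\Sigma$ at radius at least $r-(\sigma r+C)/\sigma'$. Hence $r$ is bounded on $J^+(\cC)\cap W$.

(ii) The curve can leave $W$ only through $r=R$. While it is in $W$ we have $\sigma'(r_1-r)\le t\le\sigma r+C$. This gives $r_1\le2r+2C$, so $r>R$. The length bound follows from \eqref{speed}.
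\end{proof}

\subsection{Admissible domains}
Let $\Om_0=I^-(\Sigma)$ if $\Sigma$ is closed, and let
\[
\Om_0=I^-(\Sigma)\cup\{t<\Phi_\sigma(r)-1\}
\]
in the asymptotically flat case. When $\Sigma$ is closed, a wedge means the empty set and we put $\delta=1$.

\begin{definition}
An open set $\Om\supset\Om_0$ with $I^-(\Om)=\Om$ is \emph{admissible} if the following hold.

(A1) $\overline\Om\cap M^+$ is contained in the union of a compact set and a wedge.

(A2) Every $q\in\partial\Om\setminus\Sigma$ is an interior point of a smooth spacelike disc $S\subset\overline\Om$ with $k_S(q)\ge0$.
\end{definition}

Thus $\partial\Om$ lies in $M^+$, need not be smooth, and is required to be convex only where it is strictly to the future of $\Sigma$. The set $\Om_0$ is admissible, and so is the union of two admissible sets. By (A1) and Lemma \ref{wedge}(i),
\begin{equation}\label{cpt}
J^+(\cC)\cap\overline\Om\ \text{ is compact for every compact }\cC\subset M^+ .
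\end{equation}
Every inextendible timelike curve therefore meets $\partial\Om$ exactly once, passing from $\Om$ to $M\setminus\overline\Om$.

\section{Bounds for the momenta}

Fix $\kappa>\sup_\Sigma|k|$. The purpose of this section is to prove the following estimate.

\begin{theorem}\label{mom}
There is a constant $C_0$, depending only on $(\Sigma,h,k)$, with the following property. If $\Om$ is admissible, $x\in\Om\cap M^+$ and $X$ is a future causal vector at $x$, then
\begin{equation}\label{twosided}
e^{-\kappa\ell(x)}E_0(X)\le-\ip XN\le2C_0^2\,E_0(X).
\end{equation}
\end{theorem}

\subsection{Convexity of the distance to the boundary}
For admissible $\Om$ and $x\in M^+$ let
\[
d_\Om(x)=\sup_{z\in\overline\Om}d(x,z).
\]
By \eqref{cpt} this function is finite and continuous. It is positive exactly on $\Om\cap M^+$. For $x$ in that set, the supremum is attained by a unit timelike geodesic ending at some $q\in\partial\Om\setminus\Sigma$. We write $U=U(x)$ for its initial tangent.

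This geodesic is also a longest curve from $x$ to the disc $S$ in (A2), so it is orthogonal to $S$. By Lemma \ref{var}, for every smooth curve $c$ in $M^+$ with $c(0)=x$, the function $d_\Om\circ c$ has a support $L$ at $0$ with
\begin{equation}\label{supp}
L'(0)=\ip U{c'},\qquad L''(0)\ge\ip U{\nabla_{c'}c'} .
\end{equation}
Where $d_\Om$ vanishes it is supported by $0$. We have proved the following.

\begin{proposition}\label{convex}
The function $d_\Om$ is convex along every geodesic segment in $M^+$, of any causal character. If $x\in\Om$ and the segment $\exp_x(sX)$, $0\le s\le1$, lies in $M^+$, then
\begin{equation}\label{tangent}
d_\Om(\exp_xX)\ge d_\Om(x)+\ip UX .
\end{equation}
\end{proposition}

\subsection{An estimate on the initial surface}
Fix a point $o\in\Sigma$, and let $\dist$ be the distance of $h$.

\begin{proposition}\label{lip}
There is a constant $L_0$, depending only on $(\Sigma,h,k)$, such that $d_\Om|_\Sigma$ is $L_0$-Lipschitz for every admissible $\Om$. At points of $\Om\cap\Sigma$, the part of $U$ tangent to $\Sigma$ satisfies $|U^\top|\le L_0$.
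\end{proposition}

\begin{proof}
Write $w=d_\Om|_\Sigma$ and fix $y_0\in\Sigma$. Choose $C_1$ such that $|k|<C_1(1+\dist(o,\cdot))^{-2}$ on $\Sigma$, and put
\[
\kappa_0(s)=C_1\big(1+|s-\dist(o,y_0)|\big)^{-2}.
\]
Then $|k|(y)<\kappa_0(\dist(y_0,y))$ and $\int_0^\infty\kappa_0\le2C_1$. Define $\Psi$ by $\Psi(0)=0$ and
\[
1+\Psi'(s)=(1+\delta^{-1})\exp\int_s^\infty\kappa_0 .
\]
Thus $\Psi''=-\kappa_0(1+\Psi')$ and $\delta^{-1}\le\Psi'\le L_0:=(1+\delta^{-1})e^{2C_1}$. We claim that
\begin{equation}\label{barrier}
w-\Psi(\dist(y_0,\cdot))\le w(y_0)\quad\text{on }\Sigma .
\end{equation}

In the asymptotically flat case, Lemma \ref{wedge}(ii) with $A=\overline\Om\cap M^+$ gives $w\le(\sigma r+C)/\delta$ for large $r$, with $C$ depending on $\Om$. So the left side of \eqref{barrier} tends to $-\infty$ at infinity. In both cases it therefore attains its maximum, at a point $y$. If \eqref{barrier} fails, then $s_0=\dist(y_0,y)>0$ and $w(y)>0$.

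Let $c$ be a unit speed geodesic of $h$ with $c(0)=y$, and let $L$ be as in \eqref{supp}. Maximality gives
\[
L(s)-L(0)\le\Psi(\dist(y_0,c(s)))-\Psi(s_0).
\]
Since $\dist(y_0,c(s))\le s_0+|s|$ and $c'(0)$ is arbitrary, we get $|U^\top|\le\Psi'(s_0)$. Now let $c$ be the prolongation of a minimizing geodesic from $y_0$ to $y$. Then $\dist(y_0,c(s))\le s_0+s$ for small $s$ of either sign, so $L''(0)\le\Psi''(s_0)$. On the other hand $\nabla_{c'}c'=k(c',c')n$ and $|\ip Un|\le1+|U^\top|$. Hence \eqref{supp} gives
\[
L''(0)\ge-|k|(y)\,(1+|U^\top|)>-\kappa_0(s_0)(1+\Psi'(s_0))=\Psi''(s_0).
\]
This contradiction proves \eqref{barrier}. Since $y_0$ was arbitrary, $w$ is $L_0$-Lipschitz. The bound for $U^\top$ follows from the first identity in \eqref{supp}.
\end{proof}

\subsection{Monotonicity of the particle energy}
\begin{proof}[Proof of Theorem \ref{mom}]
Put $C_0=1+2L_0$. Let $c$ be the causal geodesic with $c(0)\in\Sigma$ and $c'(s_1)=X$. On $[0,s_1]$ it lies in $\Om$. The function $d_\Om\circ c$ is convex and has supports of slope $\ip U{c'}$. So $-\ip U{c'}$ is nonincreasing, and Proposition \ref{lip} gives
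\begin{equation}\label{Ubound}
-\ip XU\le C_0\,E_0(X).
\end{equation}
A longest geodesic from $\Sigma$ is orthogonal to $\Sigma$. Thus $E_0(N)=1$, and $-\ip NU\le C_0$. For future unit timelike vectors $A,B$ and a future causal vector $X$, expanding in a frame with $e_0=A$ gives
\begin{equation}\label{boost}
|\ip XB|\le2\,|\ip XA|\,|\ip AB| .
\end{equation}
With $A=U$ and $B=N$ we obtain the upper bound in \eqref{twosided}.

For the lower bound we apply Lemma \ref{var}, with time reversed, to $S=\Sigma$. Along any smooth curve $c$ in $I^+(\Sigma)$, the function $\ell\circ c$ has at each point a support with
\begin{equation}\label{ellsupp}
L'=-\ip N{c'},\qquad L''\ge-\ip N{\nabla_{c'}c'}-\kappa\big(\ip{c'}{c'}+\ip N{c'}^2\big).
\end{equation}
For our causal geodesic this gives $L''\ge-\kappa L'^2$, that is, $(e^{\kappa L})''\ge0$. So $e^{\kappa\ell\circ c}$ is convex. Near $c(0)$ the function $\ell$ is at least the Gaussian time coordinate of $\Sigma$, so the right derivative of $e^{\kappa\ell\circ c}$ at $0$ is at least $\kappa E_0(X)$. Comparing with the slope of the support at $s_1$, we get $E_0(X)\le-e^{\kappa\ell(x)}\ip XN$.
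\end{proof}

\subsection{Regularity of the boundary}

\begin{lemma}\label{limit}
Let $\Om$ be any union of admissible sets, and let $q\in\partial\Om\setminus\Sigma$. There is a future unit timelike vector $U$ at $q$ which satisfies \eqref{Ubound} for all future causal $X$ at $q$, and such that $\exp_qY\in\overline\Om$ for all small $Y\perp U$. In particular, $\Om$ satisfies \emph{(A2)}.
\end{lemma}

\begin{proof}
Take $x_i\to q$ with $x_i$ in admissible sets $\Om_i\subset\Om$, and let $U_i$ be the corresponding vectors. Applying \eqref{Ubound} to a fixed timelike vector field, we see that a subsequence of $U_i$ converges to some $U$, which again satisfies \eqref{Ubound}. For $Y\perp U_i$ in a fixed neighbourhood of the zero section and $i$ large, the segment $\exp_{x_i}(sY)$ lies in $I^+(\Sigma)$. By \eqref{tangent} its endpoint is in $\Om_i$. Now let $i\to\infty$. The surface $\exp_q(U^\perp)$ has vanishing second fundamental form at $q$, which gives (A2).
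\end{proof}

\begin{lemma}\label{semi}
Let $\Om$ be admissible. Let $(s,y)$ be coordinates, with $y$ in a disc $\cD$, such that $\partial_s$ is future timelike, $\Sigma=\{s=0\}$ and $\partial\Om=\{s=u(y)\}$. Suppose that on this graph the components of $g$ and $g^{-1}$, the Christoffel symbols, $|\ip{\partial_s}{\partial_s}|^{-1}$ and $E_0(\partial_s)$ are bounded. Then there is a constant $C$, depending only on these bounds and on $C_0$, such that $u+C|y|^2$ is convex. Moreover, at each $y_0\in\cD$ there is a spacelike slope $\xi$, with $|\xi|\le C$ and $\beta\le C$, such that
\[
u(y)\ge u(y_0)+\xi\cdot(y-y_0)-C|y-y_0|^2\qquad\text{on }\cD .
\]
\end{lemma}

\begin{proof}
The function $u$ is continuous, because $\{s<u\}$ and $\{s>u\}$ are open. If $u(y_0)>0$, the disc of Lemma \ref{limit} is the graph of a support $\phi$ of $u$ at $y_0$. At this point $\beta=-\ip U{\partial_s}\le C_0E_0(\partial_s)$. Hence $U$ and $D\phi$ are bounded, and so is $D^2\phi=-\cA$. If $u(y_0)=0$, we take $\phi=0$, for which $\beta=E_0(\partial_s)$. Thus, for suitable $C$, the function $u+C|y|^2$ has at every point a support with nonnegative Hessian, and it is convex. The last inequality follows with $\xi=D\phi(y_0)$.
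\end{proof}

\section{Bounded momenta imply extension}

Let $\Om_*$ be the union of all admissible sets. By second countability it is the union of an increasing sequence of admissible sets $\Om_j$. Put
\[
d_*=\sup\{d_\Om(o):\ \Om\text{ admissible}\}.
\]
A priori, $\Om_*$ might run into a singularity of $M$. In this section we show that it does not.

\begin{theorem}\label{ext}
If $d_*<\infty$, then $\Om_*$ is admissible.
\end{theorem}

By Lemma \ref{limit}, only (A1) has to be proved. We assume $d_*<\infty$ throughout the section. By Proposition \ref{lip},
\begin{equation}\label{wbound}
d_\Om(y)\le d_*+L_0\dist(o,y)\qquad\text{for all admissible }\Om\text{ and all }y\in\Sigma .
\end{equation}

\subsection{Reduction to a bounded region}

\begin{lemma}\label{core}
There are a wedge $W$ and a compact set $\cC\subset\Sigma$ such that $J^-(x)\cap\Sigma\subset\cC$ for all $x\in(\Om_*\cap M^+)\setminus W$.
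\end{lemma}

\begin{proof}
Only the asymptotically flat case needs proof. Let $r_1=r_0+1$, and let $C$ be the maximum of the right side of \eqref{wbound} on the circle $\{r=r_1\}$. For fixed $\theta$, the ray $t=\sigma(r-r_1)$, $r\ge r_1$, is a geodesic in $\cE\cap M^+$. For admissible $\Om$, the function $d_\Om$ is convex on this ray, and it is bounded by Lemma \ref{wedge}(ii). Hence it is nonincreasing, and so at most $C$.

Since $\partial_t$ is a unit timelike field, it follows that $t\le\sigma r+C$ on $\Om\cap\{r\ge r_1\}$, with $C$ independent of $\Om$. Thus $\Om_*\cap M^+\cap\{r\ge R\}\subset W:=W(C,R)$ for large $R$. By Lemma \ref{wedge}(ii) we may take $\cC=\Sigma\setminus\{r>2R+2C\}$.
\end{proof}

Let $\cC'$ be a compact neighbourhood of $\cC$ in $\Sigma$, and put
\[
\cO=\cC'\cup\Big(M^+\cap J^-\big(\Om_*\cap J^+(\cC')\big)\Big).
\]
With each of its points, $\cO$ contains the causal past of that point in $M^+$. By Lemmas \ref{core} and \ref{wedge}(i), $\cO\cap\Sigma$ is relatively compact. So \eqref{wbound} shows that $\ell\le l_*$ on $\cO$ for some constant $l_*$. Also \eqref{twosided} holds on $\cO$, being trivial on $\Sigma$. In the rest of this section, implicit constants may depend on the data and on $\cO$.

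\subsection{A smooth field of observers}
The field $N$ need not be continuous. We replace it by the current of a gas of test particles of unit mass. Choose $\varphi\in C_c^\infty(\R)$ with $\varphi\ge0$ and $\varphi=1$ on $[1,2e^{\kappa l_*}]$, and define
\[
\tilde f=\varphi\circ E_0\ \text{ on }P_1,\qquad V=\int\tilde f\,p\,d\mu .
\]
The function $\tilde f$ is smooth and constant along geodesics. Its support over a compact subset of $M$ is compact. Indeed, the geodesics in question start from a compact set of vectors on $\Sigma$, and by non-imprisonment and continuous dependence they reach the given set within bounded parameter. Hence $V$ is a smooth vector field on $M$.

On $\cO$, \eqref{twosided} shows that $\tilde f=1$ when $-\ip pN\le2$, and that $\tilde f=0$ when $-\ip pN$ exceeds a fixed constant. Therefore $V-c_0N$ is future causal for some $c_0>0$, and $-\ip VN\lesssim1$. In particular $\ip VV\le-c_0^2$ on $\overline\cO$. We measure vectors, and lengths of curves, by the Riemannian metric
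\[
|X|^2=\ip XX-2\ip XV^2/\ip VV .
\]
By \eqref{twosided} and \eqref{boost}, on $\cO$ we have
\begin{equation}\label{equiv}
|V|\sim|N|\sim1,\qquad |X|\sim-\ip XV\sim-\ip XN\sim E_0(X)
\end{equation}
for future causal $X$. The first identity in \eqref{ellsupp} now gives, for a piecewise smooth curve $c$ in $\cO\setminus\Sigma$ from $x$ to $x'$,
\begin{equation}\label{length}
\begin{aligned}
|\ell(x')-\ell(x)|&\lesssim\operatorname{length}(c),\\
\ell(x')-\ell(x)&\gtrsim\operatorname{length}(c)\quad\text{if $c$ is future causal.}
\end{aligned}
\end{equation}
In particular, causal curves in $\cO$ have bounded length.

\subsection{Higher regularity estimates}
Let $\cF$ be the bundle of orthonormal frames $e=(e_0,e_1,e_2)$ with $e_0$ future directed. Let $Z_1,\dots,Z_6$ be its standard parallelization. It consists of the horizontal lifts $B_a$ of the vectors $e_a$ and three vertical fields generating the Lorentz group. By the structure equations,
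\[
[Z_A,Z_B]=c_{AB}^CZ_C ,
\]
where each $c^C_{AB}$ is a constant or a constant linear combination of curvature components.

Let $\cF_b$ be the set of frames over $\cO$ with $|e_0|\le b$. For $p$ in the relevant mass shell of $\R^{2,1}$, put $F(e,p)=f(p^ae_a)$ and $\tilde F(e,p)=\tilde f(p^ae_a)$. Then
\begin{equation}\label{frame}
p^aB_aF=0,\quad p^aB_a\tilde F=0,\quad T^{ab}=\int F\,p^ap^b\,d\mu,\quad V^a=\int\tilde F\,p^a\,d\mu .
\end{equation}
We call a function \emph{bounded to order $j$} if its derivatives $Z^I$ with $|I|\le j$ are bounded on every $\cF_b$, uniformly in $p$.

\begin{proposition}\label{higher}
The functions $F$, $\tilde F$, $V^a$ and $c^C_{AB}$ are bounded to every order. Parallel transport along curves of bounded length in $\cO$ maps each $\cF_b$ into some $\cF_{b'}$.
\end{proposition}

\begin{proof}
On the supports of $f$ and $\tilde f$ we have $E_0\sim1$. By \eqref{equiv}, for $e\in\cF_b$ the functions $F(e,\cdot)$ and $\tilde F(e,\cdot)$ are supported in a fixed compact subset of the mass shell. By \eqref{frame} and \eqref{sign}, if $F$ is bounded to order $j$, then so are the $c^C_{AB}$. If $\tilde F$ is bounded to order $j$, then so are the $V^a$. Both $F$ and $\tilde F$ are bounded to order $0$.

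Commuting $Z^I$ with the first equation in \eqref{frame}, we obtain a linear system of the form
\begin{equation}\label{commute}
p^aB_a(Z^IF)=\sum_{|J|\le|I|-1,\ |K|\le|I|}p\cdot(Z^Jc)\cdot Z^KF ,
\end{equation}
and likewise for $\tilde F$. An integral curve of $p^aB_a$ is a parallel frame along the geodesic with tangent $p^ae_a$. Let $e\in\cF_b$ and let $(e,p)$ be in the support. Followed to the past, the geodesic stays in $\cO$ and reaches $\Sigma$ after a bounded parameter, by \eqref{equiv} and \eqref{length}. Suppose that these parallel frames stay in some $\cF_{b'}$. Then the values of $Z^IF$ over $\Sigma$ are bounded by compactness. If the $c^C_{AB}$ are bounded to order $j-1$, Gronwall's inequality for \eqref{commute} shows that $F$ is bounded to order $j$. The same holds for $\tilde F$.

For $\tilde F$ the frames do stay in some $\cF_{b'}$. Indeed, the tangent of the geodesic is a unit timelike vector of bounded norm, and its product with $e_0$ is constant, so \eqref{boost} applies. Taking $j=1$, we conclude that $|\nabla V|\lesssim1$ on $\cO$.

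Now let $e_0$ be parallel along any curve $c$ in $\cO$. Then
\[
\Big|\frac d{ds}\ip{e_0}V\Big|\lesssim|c'|\,|e_0|\lesssim|c'|\,|\ip{e_0}V| ,
\]
which proves the statement on parallel transport. Hence the argument above also applies to $F$, even if $m=0$. By induction on $j$, the functions $F$ and $c^C_{AB}$ are bounded to every order. So then are $\tilde F$ and $V^a$.
\end{proof}

Let $y$ be coordinates on a small disc $\cD\subset\cC'$, smooth up to the boundary. We label by $(s,y)$ the point reached from $y$ by flowing along $V$ for time $s$. While it is in $\Om_*$, the flow line lies in $\cO$ and is uniformly timelike. By \eqref{cpt} it meets $\partial\Om_j$ at some time $u_j(y)\ge0$. By \eqref{length}, $u_j$ increases to a bounded function $u_*$.

\begin{lemma}\label{coord}
On $\{0\le s\le u_j(y),\ y\in\cD\}$, the components of $g$ and $g^{-1}$ and the function $f$ are bounded together with all their coordinate derivatives, uniformly in $j$.
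\end{lemma}

\begin{proof}
Transport a smooth frame field on $\overline\cD$ in parallel along the flow lines. By Proposition \ref{higher}, the resulting frames $e(s,y)$ lie in some $\cF_b$ for $s<u_*(y)$. Regard $e$ as a map into $\cF$. Then $\partial_se=V^aB_a$, and we write $\partial_{y^i}e=X_i^AZ_A$. The identity $[\partial_s,\partial_{y^i}]=0$ becomes
\[
(\partial_sX_i^A)Z_A=X_i^B\big((Z_BV^a)B_a-V^a[B_a,Z_B]\big).
\]
This is a linear system whose coefficients are bounded to every order. A coordinate derivative of order $q$ of a coefficient involves derivatives of the $X_i^A$ of order at most $q-1$. By induction and Gronwall's inequality, all derivatives of the $X_i^A$ are bounded.

The components of $g$ are quadratic expressions in the $V^a$ and the horizontal components of the $X_i$, so they are bounded with all derivatives. Since $\partial_s\log\sqrt{-\det g}=\dv V$ is bounded, the same holds for $g^{-1}$.

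Finally, $F(e\Lambda,p)=F(e,\Lambda p)$ for Lorentz transformations $\Lambda$, and the Lorentz generators span the tangent spaces of the mass shell. So derivatives in $p$ are controlled by vertical derivatives, and $F(e(s,y),p)$ has bounded derivatives in $(s,y,p)$. All the bounds extend to $s=u_j(y)$ by continuity.
\end{proof}

\subsection{Continuation across the boundary}

\begin{proof}[Proof of Theorem \ref{ext}]
Let $y_0\in\cC$, and take the disc $\cD$ centred at $y_0$. We claim that the flow line of $V$ from $y_0$ is still defined at $s=u_*(y_0)$. We may assume that $u_*(y_0)>0$.

By \eqref{equiv} and Lemma \ref{coord}, Lemma \ref{semi} applies to $\Om_j$ with a constant $C$ independent of $j$. Let $\xi_j$ be the slope it gives at $y_0$, and put
\[
\phi_j(y)=u_j(y_0)-j^{-1}+\xi_j\cdot(y-y_0)-C|y-y_0|^2 .
\]
For a small fixed $\rho$ and all large $j$, we have $0<\phi_j<u_j$ on $\{|y-y_0|\le\rho\}$. Let $S_j$ be the graph of $\phi_j$ over this disc, and let $x_j$ be its centre.

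The form $ds-d\phi_j$ is uniformly timelike at $(u_j(y_0),y_0)$. By Lemma \ref{coord} there is $\varepsilon_0>0$ with the following property for large $j$: every curve in $\Om_j\cap\cO\setminus\Sigma$ which starts at $x_j$ and has length at most $\varepsilon_0$ stays in the chart, and $ds-d\phi_j$ is uniformly timelike along it. Hence $S_j$ is uniformly spacelike if $\rho$ is small.

The disc $S_j$ is also acausal. A causal curve joining two of its points lies in $\Om_j\cap\cO\setminus\Sigma$. By the first inequality in \eqref{length}, the oscillation of $\ell$ on $S_j$ is $O(\rho)$. By the second, the curve has length $O(\rho)$. For small $\rho$ the function $s-\phi_j$ is therefore strictly increasing along it, which is impossible.

By Lemma \ref{coord} and \eqref{equiv}, the data on the discs $S_j$ satisfy the hypotheses of Theorem \ref{local}(iii). By Theorem \ref{local}(ii), each $x_j$ is thus the centre of a coordinate ball \emph{in $M$}, of fixed radius, on which $g$ and $g^{-1}$ are uniformly bounded in $C^1$.

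For $s<u_*(y_0)$, the flow line through $x_j$ has velocity $V^ae_a$. Here the $V^a$ are bounded, and the frame $e$ is parallel and has bounded components at $x_j$ in the new coordinates. By the equations of parallel transport, there is $\varepsilon>0$, independent of $j$, such that the flow line stays in the concentric closed ball of half the radius for
\[
\phi_j(y_0)\le s<\min\{\phi_j(y_0)+\varepsilon,\ u_*(y_0)\}.
\]
Since $\phi_j(y_0)\to u_*(y_0)$, the flow line remains in a compact subset of $M$ as $s\uparrow u_*(y_0)$. This proves the claim.

The point $(u_*(y_0),y_0)$ lies on $\partial\Om_*$, and $V$ is timelike there. Slightly later the flow line is in the open set $M\setminus\overline\Om_*$, and so are the flow lines of all points near $y_0$. Since $\cC$ is compact, the parts in $\Om_*\cap M^+$ of the flow lines from $\cC$ are contained in a compact set.

Finally, every $x\in(\Om_*\cap M^+)\setminus W$ lies on one of these flow lines. Indeed, $V$ is timelike on the compact set $J^-(x)\cap M^+\subset\cO$. So the backward flow line from $x$ reaches $\Sigma$, and by Lemma \ref{core} it does so in $\cC$. This proves (A1).
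\end{proof}

\section{Geodesic completeness}

The main theorems will follow quickly from the next statement.

\begin{theorem}\label{infinite}
Under the hypotheses of Theorem \ref{main1} or Theorem \ref{main2}, $d_*=\infty$.
\end{theorem}

Suppose that $d_*<\infty$. By Theorem \ref{ext}, $\Om_*$ is the largest admissible set. Choose a smooth future timelike vector field on $M$. In the asymptotically flat case we take it equal to $\partial_t$ near the wedge of Lemma \ref{core}. Its flow identifies $M$ with an open subset of $\R\times\Sigma$, in which
\[
\Om_*=\{s<u(y)\},\qquad u\ge0 .
\]
By Lemma \ref{semi}, $u$ is locally semiconvex, and where it is differentiable its slope is spacelike with $\beta$ locally bounded. Every subgradient of $u$ is a convex combination of limits of gradients, so the same is true of all subgradients.

\subsection{Absence of strictly convex points}

\begin{lemma}\label{push}
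At no point $y_0\in\Sigma$ does $u$ have a support whose graph is spacelike with positive definite second fundamental form at $y_0$.
\end{lemma}

\begin{proof}
Suppose that $\phi$ is such a support. For small $\varepsilon,\rho>0$, the graph $S$ of
\[
\phi(y)+\varepsilon\big(\rho^2/2-|y-y_0|^2\big),\qquad|y-y_0|\le\rho,
\]
is spacelike with $k_S>0$. Its boundary $\partial S$ lies in $\Om_*$, and its centre lies outside $\overline\Om_*$. Hence $\Om'=\Om_*\cup I^-(S)$ is strictly larger than $\Om_*$. It satisfies (A1), since $J^-(S)\cap M^+$ is compact.

Let $x\in\partial I^-(S)\setminus S$. A causal curve joins $x$ to a point $q\in S$. If $q$ were interior to $S$, the curve would be in $I^-(S)$ just before $q$, and then $x$ would be in $I^-(S)$. So $q\in\partial S$, and $x\in\Om_*$. It follows that every point of $\partial\Om'$ lies on $\partial\Om_*$ or in the interior of $S$. In both cases (A2) holds. Thus $\Om'$ is admissible, which is a contradiction.
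\end{proof}

\subsection{An upper bound for the extrinsic curvature}
Mollify $u$ in a locally finite family of charts and patch with a partition of unity. This gives smooth functions, which we now denote by $u_j$. They converge to $u$ locally uniformly, and their Hessians are locally bounded below, uniformly in $j$. It follows that if $y_j\to y$, every limit point of $Du_j(y_j)$ is a subgradient of $u$ at $y$. So over any compact set the graphs $\Sigma_j$ of $u_j$ are uniformly spacelike for large $j$. We write $\nu_j$, $k_j$, $K_j$ and $dA_j$ for their normal, second fundamental form, Gauss curvature and area element.

\begin{proposition}\label{upper}
For every $\psi\in C_c(\Sigma)$ with $\psi\ge0$,
\[
\limsup_{j\to\infty}\int_{\Sigma_j}\psi\,\det k_j\,dA_j\le\int_{\{k<0\}}\psi\,\det k\,dA .
\]
\end{proposition}

\begin{proof}
We may assume that $\psi$ is supported in a small open coordinate disc $\cD$. By \eqref{graph},
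\[
\det k_j\,dA_j=b\,\det(D^2u_j+\cA)\,dy ,
\]
where $b>0$ and $\cA$ are smooth functions of the spacelike jet $(y,u_j,Du_j)$. These jets stay in a compact set. Choose $\Lambda$ so large that $Q=\Lambda I-\cA$ is positive definite on that set, and that $v_j=u_j+\Lambda|y|^2/2$ satisfies $D^2v_j\ge I$ on $\overline\cD$. Put $v=u+\Lambda|y|^2/2$.

We pass to the Legendre transforms
\[
v_j^*(\xi)=\max_{y\in\overline\cD}\big(\xi\cdot y-v_j(y)\big),\qquad v^*(\xi)=\max_{y\in\overline\cD}\big(\xi\cdot y-v(y)\big).
\]
The maximizers $Y_j=Dv_j^*$ and $Y=Dv^*$ are 1-Lipschitz, and $Y_j\to Y$ locally uniformly. The sets $Y_j^{-1}(\cD)$ are uniformly bounded, and on them $Y_j$ is the inverse of $Dv_j$. Changing variables, we get
\[
\int\psi\,\det k_j\,dA_j=\int\psi(Y_j)\,b\,\det(I-Q\,DY_j)\,d\xi ,
\]
where $b$ and $Q$ are evaluated at $(Y_j,u_j(Y_j),\xi-\Lambda Y_j)$.

The integrand is a linear combination of $1$, the entries of $DY_j$ and $\det DY_j$, with uniformly convergent coefficients. Both $DY_j$ and $\det DY_j=\partial_1(Y_j^1\partial_2Y_j^2)-\partial_2(Y_j^1\partial_1Y_j^2)$ converge weak-$*$ in $L^\infty$ to the corresponding expressions in $Y$. Hence the integrals converge to
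\begin{equation}\label{lim}
\int\psi(Y)\,b\,\det(I-QH)\,d\xi,\qquad H=DY .
\end{equation}

Consider a point $\xi$ at which $Y$ is differentiable and $y=Y(\xi)\in\cD$. Then $\xi$ is a subgradient of $v$ at $y$, the matrix $H$ is symmetric and nonnegative, and
\begin{equation}\label{taylor}
v^*(\xi+\zeta)=\xi\cdot y-v(y)+\zeta\cdot y+\tfrac12\zeta\cdot H\zeta+o(|\zeta|^2).
\end{equation}
Since the matrices are $2\times2$, the number $\det(I-QH)=\det Q\,\det(Q^{-1}-H)$ is positive only if $H<Q^{-1}$ or $H>Q^{-1}$.

Suppose first that $H<Q^{-1}$, and choose $H'$ with $H<H'<Q^{-1}$. In the inequality $v(y+z)\ge(\xi+\zeta)\cdot(y+z)-v^*(\xi+\zeta)$ take $\zeta=H'^{-1}z$. By \eqref{taylor}, for small $z$,
\[
v(y+z)\ge v(y)+\xi\cdot z+\tfrac12z\cdot H'^{-1}z .
\]
So $u$ has a support $\phi$ at $y$ with $D\phi=\xi-\Lambda y$ and $D^2\phi+\cA=H'^{-1}-Q>0$. Lemma \ref{push} excludes this case.

Suppose next that $H>Q^{-1}$. The set $Y^{-1}(y)$ of subgradients of $v$ at $y$ is convex, and $\xi$ is isolated in it because $H$ is invertible. Hence
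\begin{equation}\label{inj}
Y^{-1}(y)=\{\xi\}.
\end{equation}
For $z=Y(\xi+\zeta)-y=H\zeta+o(|\zeta|)$ we have, by \eqref{taylor},
\[
v(y+z)=(\xi+\zeta)\cdot(y+z)-v^*(\xi+\zeta)=v(y)+\xi\cdot z+\tfrac12\zeta\cdot H\zeta+o(|\zeta|^2).
\]
Therefore every support $\phi$ of $u$ at $y$ has $D\phi=\xi-\Lambda y$ and $D^2\phi+\Lambda I\le H^{-1}$, that is,
\[
D^2\phi+\cA\le H^{-1}-Q<0 .
\]
If $u(y)>0$, this contradicts (A2). So $u(y)=0$, and we may take $\phi=0$. Then the jet is $(y,0,0)$, and $\cA\le H^{-1}-Q<0$. Thus $k(y)<0$, and
\[
b\,\det(I-QH)=b\,\det(H^{-1}-Q)\det H\le(b\det\cA)(y,0,0)\,\det H .
\]

We have shown that, almost everywhere, the integrand of \eqref{lim} is positive only at points of this last kind. By \eqref{inj}, $Y$ is injective on the set of these points, and it maps this set into $\{k<0\}$. Since $(b\det\cA)(y,0,0)\,dy=\det k\,dA$, the area formula completes the proof.
\end{proof}

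\subsection{The Gauss--Bonnet formula}

\begin{proof}[Proof of Theorem \ref{infinite} for closed $\Sigma$]
On $\Sigma_j$ put $E=-\ip p{\nu_j}\ge m$. The current $\int f\,p\,d\mu$ is divergence free, so $\int_{\Sigma_j}\int fE\,d\mu\,dA_j=\cN$. By \eqref{gauss} and the Gauss--Bonnet formula,
\[
\int_{\Sigma_j}\det k_j\,dA_j=m\cN-2\pi\chi(\Sigma)+\int_{\Sigma_j}\int f\,E(E-m)\,d\mu\,dA_j .
\]
The last integral has a positive lower bound for large $j$. Indeed, a geodesic on which $f>0$ meets $\partial\Om_*$, so $f$ has a positive lower bound near some point of $P_m$ over $\partial\Om_*$. The normals $\nu_j$ stay in a compact set, and $E=m$ for at most one $p$ in each fibre. By \eqref{mass} we obtain $\liminf_j\int\det k_j\,dA_j>\Theta$. This contradicts Proposition \ref{upper} with $\psi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite} for asymptotically flat data]
Far out we have $(s,y)=(t,r,\theta)$. By Lemma \ref{core} and the inclusion $\Om_0\subset\Om_*$, we have $|u-\sigma r|\le C$ there. Fix a large $R$. In this proof constants are independent of $R$ and $j$.

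Dividing $t$ and $r$ by $R$ turns $g_{\alpha,a}$ into a constant multiple of $g_{\alpha,a/R}$, and turns $u$ into $u^R(r,\theta)=u(Rr,\theta)/R$. On $\frac12\le r\le3$, the spacelike slopes and the Christoffel symbols of $g_{\alpha,a/R}$ are bounded. So (A2) and \eqref{graph} give $D^2u^R\ge-C$ in the coordinates $(r,\theta)$.

We choose the approximations $u_j$ to be convolutions in $(r,\theta)$ on $\frac34R\le r\le\frac52R$. For large $j$, their rescalings satisfy $D^2u_j^R\ge-C$ and $|u_j^R-\sigma r|\le C/R$ on $\frac34\le r\le\frac52$. Taylor's formula, and integration of the inequality $|D^2u_j^R|\le\tr D^2u_j^R+C$, give
\begin{equation}\label{annulus}
\sup_{1\le r\le2}|D(u_j^R-\sigma r)|\le CR^{-1/2},\qquad\int_{1\le r\le2}|D^2u_j^R|\,dr\,d\theta\le C .
\end{equation}

In local Minkowski coordinates, the part of $\Sigma_j$ with $R\le r\le2R$ is the graph of $u_j+a\theta$. Write the gradient of this function as $\tanh\lambda\,(\cos\vartheta,\sin\vartheta)$. By \eqref{annulus}, $\tanh\lambda=\sigma+O(R^{-1/2})$, and $\vartheta-\theta=O(R^{-1/2})$ is single valued. The vectors
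\[
e_1=(\sinh\lambda,\ \cosh\lambda\cos\vartheta,\ \cosh\lambda\sin\vartheta),\qquad e_2=(0,-\sin\vartheta,\cos\vartheta)
\]
form a well defined orthonormal frame on this annulus. Its connection form is $\ip{\nabla e_1}{e_2}=\cosh\lambda\,d\vartheta$.

For $R\le\rho\le2R$, the field $e_1$ points out of the disc $\Sigma_j(\rho)\subset\Sigma_j$ bounded by the circle $\{r=\rho\}$. So the tangent of this circle does not wind relative to $e_2$, and the Gauss--Bonnet formula reads
\[
\int_{\Sigma_j(\rho)}K_j\,dA_j=2\pi-\oint_{r=\rho}\cosh\lambda\,d\vartheta
=2\pi-\frac{2\pi\alpha}{\sqrt{1-\sigma^2}}+O(R^{-1/2})\oint_{r=\rho}|d\vartheta| .
\]
Here we used $\oint d\vartheta=2\pi\alpha$. We average over $\rho\in[R,2R]$. By \eqref{annulus}, the average of $\oint|d\vartheta|$ is bounded. The average of the indicator functions of the discs is a function $\psi\in C_c(\Sigma)$ with $0\le\psi\le1$. Since $\det k_j\ge-K_j$ by \eqref{gauss}, Proposition \ref{upper} gives
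\[
\Theta\ge\limsup_{j\to\infty}\int\psi\det k_j\,dA_j\ge\frac{2\pi\alpha}{\sqrt{1-\sigma^2}}-2\pi-CR^{-1/2}.
\]
For large $R$ this contradicts \eqref{sigma}.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
By Theorem \ref{infinite} and Proposition \ref{lip}, there are admissible sets $\Om_i$ with $d_{\Om_i}(y)\to\infty$ for every $y\in\Sigma$. Let $c:[0,s_*)\to M$ be a future inextendible causal geodesic with $c(0)=y\in\Sigma$. By \eqref{tangent} and \eqref{Ubound}, for large $i$,
\[
d_{\Om_i}(c(s))\ge d_{\Om_i}(y)-C_0\,E_0(c'(0))\,s .
\]
If $s_*$ were finite, then for large $i$ the whole geodesic would lie in the compact set $J^+(y)\cap\overline\Om_i$, which is impossible. Hence $s_*=\infty$. Every inextendible causal geodesic meets $\Sigma$, so $M$ is future causally geodesically complete.

Every point of $M^+$ lies on such a geodesic, so the same inequality shows that the $\Om_i$ cover $M^+$. Theorem \ref{mom} now gives \eqref{blue} with $C=2C_0^2$. If $E_{\max}$ is the largest initial energy on the support of $f_0$, it follows that
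\[
T(N,N)\le\tfrac{2\pi}3\,(CE_{\max})^3\sup f_0\qquad\text{on }M^+ .
\]
This bounds all components of $T$ in frames with $e_0=N$, and by \eqref{sign} all components of the curvature.

Finally, the time reverse of an asymptotically flat data set is again asymptotically flat, with $a$ replaced by $-a$. This gives past completeness in Theorem \ref{main1}.
\end{proof}

\end{document}
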